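# Systems of multiplicative stochastic heat equations: global stochastic flows and a sharp threshold for blow-up

Claude

*Autonomous unpublished manuscript*

**Abstract.** The known global pathwise theories for the undamped equation $(\partial_t-\Delta)u=F(u)\xi$ rest on the maximum principle and are confined to scalar $u$. We treat systems. For Gaussian noise that is white in time, we prove that the equation generates a global, locally Lipschitz stochastic flow. This holds in every dimension and throughout the subcritical regime, for $C^{1,1}$ coefficients of linear growth. For systems of two-dimensional generalised parabolic Anderson equations, we find the exact logarithmic regularity of the noise at which pathwise global existence is lost. Spatial white noise lies on the threshold and gives global solutions. Beyond the threshold, a two-component system with bounded smooth coefficients blows up in finite time.

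## 1. Introduction

Let $\mathbb T^d=(\mathbb R/2\pi\mathbb Z)^d$, $\mathscr L=\partial_t-\Delta$ and $P_t=e^{t\Delta}$. We study
$$\mathscr Lu=\sum_{i=1}^qF_i(u)\,\xi_i,\qquad u(t,\cdot):\mathbb T^d\to\mathbb R^n .$$
If the noise has parabolic regularity $-1-\kappa$, the equation is subcritical for $\kappa<1$. Regularity structures [H] and paracontrolled calculus [GIP] solve it pathwise for short times. The basic global question is whether, for one realisation of the noise, the solutions from *all* initial data exist for all times.

**Previous results.** For $n=1$, Chandra, Feltes and Weber [CFW] proved this for $\kappa<0.132$. Shen, Zhu and Zhu reached $\kappa<(7-\sqrt{33})/8$ in [SZZ1], and $\kappa<\sqrt5-2$ on the plane in [SZZ2]. Bringmann and Cao [BC] treated the sine-Gordon model up to $6\pi$. Esquivel and Schwarzfischer [ES] then covered the full subcritical regime for bounded, sufficiently smooth $F$. Sauer and Steele [SS] extended their argument to the scalar generalised KPZ equation. The results for general $F$ all use a maximum or comparison principle, which systems lack.

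For noise that is white in time, Itô calculus gives a global solution for each initial datum, but the null set depends on the datum. Kolmogorov's criterion cannot remove this dependence in infinite dimensions. The existence of a stochastic flow for nonlinear multiplicative noise is therefore a long-standing problem; see [Fl], [HP, Remark 1.3] and the introductions of [HN, EW]. Rough path methods [HN] need assumptions that general maps $u\mapsto\sigma(u(\cdot))$ do not satisfy. Esquivel and Weber [EW] recently constructed a flow for the scalar one-dimensional Allen–Cahn equation with $\sigma\in C_b^5$, using the cubic damping and the maximum principle.

### 1.1 Noise that is white in time

Let $W=(W^1,\dots,W^q)$ be a centred Gaussian noise on $\mathbb R\times\mathbb T^d$ with stationary independent increments in time. Assume that each $W^i$ is a worthy martingale measure [W] with dominating measure $dt\,\Gamma(dy,dy')$. Here $\Gamma$ is symmetric and positive semidefinite, and for some $\alpha\in(0,1]$,
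$$\Gamma\big(B(y,r)\times B(y',r)\big)\le Cr^{2d-2+2\alpha}\qquad(y,y'\in\mathbb T^d,\ 0<r\le1).\tag{1}$$
This corresponds to parabolic regularity just below $\alpha-2$, so $\alpha>0$ is exactly subcriticality. Examples are:

- space-time white noise in $d=1$, with $\alpha=\frac12$;
- spatial covariance $(1-\Delta)^{-(d-\gamma)/2}$ for $0<\gamma<\min(2,d)$, with $\alpha=1-\gamma/2$;
- any bounded spatial covariance, including finitely many Brownian motions, with $\alpha=1$.

Consider the Itô system
$$du=(\Delta u+b(u))\,dt+\sum_{i=1}^q\sigma_i(u)\,dW^i.\tag{2}$$
Give $\mathbb R^n$ the maximum norm. Let $E=C(\mathbb T^d;\mathbb R^n)$, with supremum norm $\|\cdot\|$ and closed balls $B_R$.

**Theorem A.** *Let $d,n,q\ge1$ and assume (1). Let $b,\sigma_i:\mathbb R^n\to\mathbb R^n$ be globally Lipschitz, with locally Lipschitz derivatives. There are random maps $\Phi_{s,t}:E\to E$, $s\le t$, with the following properties.*

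*(a) For each $s$ and $f$, the process $\Phi_{s,\cdot}f$ is almost surely the mild Itô solution of (2) started from $f$ at time $s$.*

*(b) For every $\omega$, the map $(s,t,f)\mapsto\Phi_{s,t}f$ is continuous, $\Phi_{s,s}=\mathrm{id}$, and $\Phi_{r,t}\Phi_{s,r}=\Phi_{s,t}$ for all $s\le r\le t$. Each $\Phi_{s,t}$ is Lipschitz on bounded sets, and is compact if $s<t$.*

*(c) For every $p\ge1$ there is $C$ such that, for all $R,T\ge1$,*
$$\mathbb E\sup_{0\le s\le t\le T}\ \sup_{f\in B_R}\|\Phi_{s,t}f\|^p\le Ce^{CT}R^p.$$

*(d) Suppose the time shifts of $W$ are realised by a measurable group $(\vartheta_r)$ of measure-preserving maps. Then $\Phi$ can be chosen so that $\Phi_{s+r,t+r}(\omega)=\Phi_{s,t}(\vartheta_r\omega)$ for all $r$, $s\le t$ and $\omega$. Thus (2) generates a random dynamical system.*

*If the coefficients are only Lipschitz, (c) still holds for the Itô solutions, with $s=0$ and $f$ ranging over any countable subset of $B_R$.*

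The smoothness required does not grow as $\alpha\downarrow0$, and $\sigma$ may be unbounded. Both features go beyond the results above even for $n=1$.

### 1.2 The generalised parabolic Anderson model

We now take the setting of [SZZ1], for systems. Let $d=2$, $\kappa\in(0,\frac13)$, $\beta=1-\kappa$ and $F_l\in C_b^3(\mathbb R^n;\mathbb R^n)$. We write $\Delta_j$ for the Littlewood–Paley blocks, $\|\cdot\|_\gamma$ for the norm of $C^\gamma=B^\gamma_{\infty,\infty}$, and $\prec,\circ,\succ$ for Bony's decomposition. Repeated noise indices are summed.

For a noise $\eta$ on $\mathbb R\times\mathbb T^2$ put
$$X(t)=\int_{-\infty}^te^{s-t}P_{t-s}\eta(s)\,ds,\qquad \|\eta\|_{(a)}=\sup_{t\in\mathbb R,\ j\ge-1}\frac{\|\Delta_j\eta(t)\|_\infty}{2^j(j+2)^a}.$$
A *smooth pair* $(\eta,\Theta)$ consists of $\eta\in C_b^\infty$ and $\Theta_{il}=X_i\circ\eta_l-c_{il}$, with constants $c_{il}$. Its equation is
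$$\mathscr Lu=F_l(u)\eta_l-c_{il}\,(DF_l\,F_i)(u).\tag{3}$$
An *enhanced noise of order $a$* is a limit in $L^\infty(\mathbb R;C^{-1-\kappa}\times C^{-2\kappa})$ of smooth pairs with $\|\eta\|_{(a)}$ bounded. Such a noise lies in $C^{-1-\varepsilon}$ for every $\varepsilon>0$.

We recall the local theory from [GIP, Theorem 5.4] and [SZZ1, Section 3]. Its fixed point proof is unchanged for systems; see also [BCCH]. For $u_0\in C^\beta$ there is a unique maximal solution on $[0,T^*)$, and $\|u(t)\|_\beta$ is unbounded if $T^*<\infty$. It is the locally uniform limit of the solutions of (3). As long as $\eta$ and $\Theta$ are smooth, it solves (3) with $X\circ\eta-\Theta$ in place of $c$.

**Theorem B.** *(i) For every enhanced noise of order $\frac12$ and every $u_0\in C^\beta$, the solution is global. With $C$ independent of $u_0$ and $t$,*
$$\|u(t)\|_\beta\le(2+\|u_0\|_\beta)^{Ce^{Ct}}.\tag{4}$$

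*(ii) For every $a>\frac12$ there are an enhanced noise of order $a$ and a smooth initial datum for which the solution of*
$$\mathscr Lu_1=\cos(u_2)\,\eta_1+\sin(u_2)\,\eta_2,\qquad \mathscr Lu_2=\cos(u_1)\,\eta_3+\sin(u_1)\,\eta_4\tag{5}$$
*becomes unbounded in finite time. For $a=\frac12$, this system can grow doubly exponentially.*

**Corollary C.** *Let $\eta_1,\dots,\eta_q$ be independent spatial white noises on $\mathbb T^2$. Almost surely, the renormalised system has a global solution for every $u_0\in C^\beta$.*

By (ii), the deterministic global theorems for scalar equations are false for two components, however small $\kappa>0$ is.

We work on the torus and do not treat superlinear drifts. The noise in (ii) is deterministic and depends on time. We do not settle systems driven by time-independent Gaussian noise rougher than planar white noise.

### 1.3 Ideas and credit

Theorem A is proved by induction on time scales, without regularity structures. Suppose that on intervals of length $h$ the solution map is close to the heat semigroup, simultaneously for all data. After a bounded number of such steps, the set of all reachable states has small *local* metric entropy. This set is independent of the future noise. Itô estimates and a union bound then control all trajectories on a much longer interval.

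Balancing entropy against concentration goes back to Davie [D]. Iterated coverings under a smoothing map are standard in the theory of attractors [EFNT]. The point here is that each estimate supplies the other at the next scale.

The moving frequency cut-off in Theorem B(i) is in the spirit of Hairer and Rosati [HR]. The example in (ii) switches frequencies as in Meshkov's construction [M]. It adjusts resonant products by fast oscillations, as in [CF].

## 2. A discretisation and two Itô estimates

Put $W^0(dr,dy)=dr\,dy$, $\sigma_0=b$ and $\sigma=(\sigma_0,\dots,\sigma_q)$, and include $W^0$ in $W$. Let $G_t$ be the heat kernel and $|x-y|$ the distance on the torus. For predictable $g$ write
$$\mathcal J_sg(t,x)=\sum_{i=0}^q\int_s^t\!\!\int G_{t-r}(x-y)\,g_i(r,y)\,W^i(dr,dy).$$

**Lemma 1.** *For $p\ge p_0=4(d+2)/\alpha$, $\tau\le1$ and $x_0\in\mathbb T^d$,*
$$\Big\|\sup_{\substack{s\le t\le s+\tau\\|x-x_0|\le\sqrt\tau}}|\mathcal J_sg(t,x)|\Big\|_{L^p}\le C\sqrt p\,\tau^{\alpha/2}\sup_{s\le r\le s+\tau,\ y}e^{-2|y-x_0|/\sqrt\tau}\|g(r,y)\|_{L^p}.$$

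*Proof.* Normalise the supremum on the right to be $1$. Add $dy\,dy'$ to $\Gamma$, which preserves (1), and define the seminorm $\|\phi\|_\Gamma^2=\iint\phi(y)\phi(y')\,d\Gamma$.

The Burkholder–Davis–Gundy constant is $O(\sqrt p)$ [CK]. Together with Minkowski's inequality (and Cauchy–Schwarz in time for $i=0$), this gives, for deterministic $k$,
$$\Big\|\int_s^{s+\tau}\!\!\!\int k\,g\,dW\Big\|_{L^p}^2\le Cp\int_s^{s+\tau}\big\||k(r,\cdot)|\,e^{2|\cdot-x_0|/\sqrt\tau}\big\|_\Gamma^2\,dr .$$
Let $\bar G_r(y)=r^{-d/2}e^{-c|y|^2/r}$. The Gaussian bounds on $G$ and its derivatives give $G_r\le C\bar G_r$ and
$$|G_r(x-y)-G_r(x'-y)|\le C\big(|x-x'|^2/r\big)^{\alpha/4}\big(\bar G_r(x-y)+\bar G_r(x'-y)\big),$$
$$|G_{r+\delta}-G_r|\le C(\delta/r)^{\alpha/4}(\bar G_r+\bar G_{r+\delta}).$$
For $r\le\tau$ and $|x-x_0|\le\sqrt\tau$, the exponential weight is absorbed into $\bar G_r(x-\cdot)$ by decreasing $c$. Summing (1) over cubes of side about $\sqrt r$ gives $\|\bar G_r(x-\cdot)\|_\Gamma^2\le Cr^{\alpha-1}$. Hence, on the cylinder in the statement,
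$$\|\mathcal J_sg(t,x)-\mathcal J_sg(t',x')\|_{L^p}\le C\sqrt p\,\tau^{\alpha/2}\Big(\frac{|t-t'|+|x-x'|^2}{\tau}\Big)^{\alpha/4}.$$
Since $\mathcal J_sg(s,\cdot)=0$, Kolmogorov's chaining finishes the proof. It costs a factor $C\sum_j2^{j(d+2)/p-j\alpha/2}$, which is bounded for $p\ge p_0$. ∎

As usual, Lemma 1 and Picard iteration give a unique continuous Itô solution $U_{s,t}f$ for Lipschitz $\sigma$. It has all moments and is continuous in probability in $(s,f)$.

**The scheme.** Fix
$$\theta=\frac{\alpha}{6(d+1)},\qquad m=\lceil4/\theta\rceil .$$
Let $M>m$ be a perfect square depending only on $d$ and $\alpha$; it is chosen in (13). Put $h_k=M^{-k}$. An *interval of level $k$* is $[ih_k,(i+1)h_k]$ with $i\in\mathbb Z$.

Fix a large $\ell$ and call the elements of $h_\ell\mathbb Z$ *grid times*. Partition $\mathbb T^d$ into cubes $Q$ of side $2\pi\sqrt{h_\ell}$, with centres $y_Q$. For an interval $I=[s,t]$ of level $\ell$ define
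$$\Phi^\ell_If=P_{h_\ell}f+\sum_Q\sigma(f(y_Q))Z_{I,Q},\qquad Z_{I,Q}(x)=\int_{I\times Q}G_{t-r}(x-y)\,W(dr,dy),$$
using continuous versions of the $Z_{I,Q}$. Composing these maps defines $\Phi^\ell_{s,t}$ for all grid times $s\le t$. For every $\omega$ these are continuous maps of $E$ with the flow property. Different steps are independent and identically distributed. Write
$$N_{s,t}f=N_{[s,t]}f=\Phi^\ell_{s,t}f-P_{t-s}f .$$
For fixed $f$, the scheme agrees almost surely at grid times with the solution of
$$u(t)=P_{t-s}f+\mathcal J_s(\sigma(\bar u))(t).\tag{6}$$
Here $\bar u(r,y)=u(r_-,y_Q)$ for $y\in Q$, and $r_-$ is the last grid time before $r$.

**No constant or smallness threshold below depends on $\ell$.**

We use the localised norms
$$\|f\|_{x,h}=\sup_ye^{-|x-y|/\sqrt h}|f(y)|.$$
The Gaussian bounds give $C_0=C_0(d)\ge1$ with
$$\|P_tf\|_{x,H}+\sqrt t\,\|\nabla P_tf\|_{x,H}\le C_0\|f\|_{x,H}\qquad(0<t\le H\le1).\tag{7}$$
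For $h\le H$, the triangle inequality gives
$$|\phi(y)|\le A\|f\|_{y,h}+B\ \text{ for all }y\quad\Longrightarrow\quad\|\phi\|_{x,H}\le A\|f\|_{x,H}+B\ \text{ for all }x.\tag{8}$$

**Lemma 2.** *Let $\operatorname{Lip}\sigma\le L$, and let $\tau\ge h_\ell$ be sufficiently small depending on $L$. Let $s\le t\le s+\tau$ with $s,t$ grid times, and let $f,f'\in E$ be deterministic. Outside an event of probability at most $\exp(-\tau^{-\alpha/3})$,*
$$|N_{s,t}f-N_{s,t}f'|(x)\le\tau^{\alpha/5}\|f-f'\|_{x,\tau}\qquad\text{for all }x.$$
*If $\tau=t-s=h_\ell$, the event can be chosen independently of $f$ and $f'$.*

*Proof.* Take $p=\tau^{-\alpha/2}$, so that $\sqrt p\,\tau^{\alpha/2}=\tau^{\alpha/4}$. Fix $x_0$, let $u,u'$ solve (6) from $f,f'$, and put
$$\mathcal D=\sup_{s\le r\le s+\tau,\ y}e^{-|y-x_0|/\sqrt\tau}\|u(r,y)-u'(r,y)\|_{L^p}<\infty .$$
The cubes have diameter $O(\sqrt\tau)$, so the same weighted norm of $\sigma(\bar u)-\sigma(\bar u')$ is at most $CL\mathcal D$. Apply Lemma 1 at every centre and use (7) and (8). This gives
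$$\mathcal D\le C_0\|f-f'\|_{x_0,\tau}+CL\tau^{\alpha/4}\mathcal D.$$
Absorbing the last term and applying Lemma 1 again,
$$\Big\|\sup_{|x-x_0|\le\sqrt\tau}|N_{s,t}f-N_{s,t}f'|(x)\Big\|_{L^p}\le CL\tau^{\alpha/4}\|f-f'\|_{x_0,\tau}.$$
A random variable exceeds $e$ times its $L^p$ norm with probability at most $e^{-p}$. Take a union bound over a $\sqrt\tau$-net of $O(\tau^{-d/2})$ points $x_0$. Since $\|\cdot\|_{x_0,\tau}\le e\|\cdot\|_{x,\tau}$ for $|x-x_0|\le\sqrt\tau$, the first claim follows.

For a single step, the supremum in the last display is bounded, for all $f,f'$, by
$$CL\|f-f'\|_{x_0,\tau}\sum_Qe^{|y_Q-x_0|/\sqrt\tau}\sup_{|x-x_0|\le\sqrt\tau}|Z_{I,Q}(x)|.$$
By Lemma 1, the sum has $L^p$ norm at most $C\tau^{\alpha/4}\sum_Qe^{-|y_Q-x_0|/\sqrt\tau}\le C\tau^{\alpha/4}$. Conclude as before. ∎

## 3. The induction on scales

In this section $\sigma(0)=0$ and $\operatorname{Lip}\sigma\le L$. In particular $N_{s,t}0=0$. An interval $I$ of level $k\le\ell$ and length $h=h_k$ is *good* if
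$$|N_If-N_If'|(x)\le h^\theta\|f-f'\|_{x,h}+h^2\qquad\text{for all }f,f'\in B_{1/h}\text{ and all }x.\tag{9}$$
This is a closed condition on finitely many fields $Z_{I',Q}$, so it is an event.

**Proposition 3.** *There is $k_0$, depending on $\sigma$ only through $L$ and $n$, such that the following holds for $k_0\le k\le\ell$. With probability at least $1-\varepsilon_k$, where $\varepsilon_k=\exp(-h_k^{-\alpha/5})$, a given interval of level $k$ and all its subintervals of levels $k,\dots,\ell$ are good.*

*Proof.* Let $J$ have level less than $\ell$ and sufficiently small length $H=Mh$. Let $I_i=[t_{i-1},t_i]$, $1\le i\le M$, be its subintervals of length $h$. We shall prove
$$\mathbb P(I_1,\dots,I_M\text{ are good and }J\text{ is not})\le\exp(-H^{-\alpha/4}).\tag{10}$$
This suffices. A shortest bad interval either has level $\ell$, where Lemma 2 applies, or is as in (10). So the probability of finding a bad interval is at most $\sum_{j\ge k}M^{j-k}\exp(-h_j^{-\alpha/4})\le\varepsilon_k$.

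To prove (10), fix $x_0$ in a $\sqrt H$-net of $O(H^{-d/2})$ points, and write $|\cdot|_*=\|\cdot\|_{x_0,H}$. A *trajectory* is a sequence $f_i=\Phi^\ell_{t_0,t_i}f$ with $f\in B_{1/H}$. Let $\mathcal K_i$ be the set of all possible values of $f_i$.

**Step 1: deterministic stability.** Suppose $I_1,\dots,I_l$ are good. By (9) with $f'=0$, we have $\|f_i\|\le(1+h^\theta)\|f_{i-1}\|+h^2$. For small $h$, induction gives $\mathcal K_i\subset B_{2/H}\subset B_{1/h}$ for $i\le l$.

For $j<l$ we have the discrete Duhamel formula
$$N_{t_j,t_l}f_j=\sum_{i=j+1}^lP_{t_l-t_i}N_{I_i}f_{i-1}.$$
For two trajectories put $\mathcal D=\max_{j\le i\le l}|f_i-f_i'|_*$. By (7)–(9),
$$\mathcal D\le C_0|f_j-f_j'|_*+C_0M(h^\theta\mathcal D+h^2).$$
Take $h$ so small that $C_0Mh^\theta\le\frac12$. Absorb $\mathcal D$ and insert the result into the Duhamel formula. With $C_1=2C_0^2$ we obtain
$$\begin{aligned}|f_l-f_l'|_*&\le C_1\big(|f_j-f_j'|_*+Mh^2\big),\\ |N_{t_j,t_l}f_j-N_{t_j,t_l}f_j'|_*&\le C_1(l-j)\big(h^\theta|f_j-f_j'|_*+h^2\big).\end{aligned}\tag{11}$$

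**Step 2: entropy after $m$ steps.** All diameters refer to $|\cdot|_*$. Let $A\subset B_{1/h}$ have diameter at most $r$, where $r\ge h^2$. We claim that $P_hA$ splits into at most $\exp(h^{-\alpha/6})$ sets of diameter at most $h^\theta r$.

Fix $f^0\in A$. For $f\in A$ consider
$$\phi_f=e^{-|\cdot-x_0|/\sqrt H}P_h(f-f^0).$$
By (7), $\|\phi_f\|\le Cr$ and $\operatorname{Lip}\phi_f\le Cr/\sqrt h$. Outside the ball of radius $5\sqrt H\log(1/h)$ about $x_0$, we have $|\phi_f|\le2h^4\le h^\theta r/4$.

Inside this ball, take a net of mesh $ch^{1/2+\theta}$ with $c$ small. It has at most $C(\sqrt M\,h^{-\theta}\log(1/h))^d$ points. Record $\phi_f$ at each point to precision $h^\theta r/4$; there are at most $(Ch^{-\theta})^n$ possibilities per point. Two functions with the same record differ by at most $h^\theta r$ everywhere. For small $h$, the logarithm of the number of records is at most $h^{-(d+1)\theta}=h^{-\alpha/6}$. This proves the claim.

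Now suppose $I_1,\dots,I_m$ are good, and let $i\le m$. By the claim, (8) and (9), the set $\Phi^\ell_{I_i}A$ is a union of at most $\exp(h^{-\alpha/6})$ sets of diameter at most $2h^\theta r+h^2$. Start from $\mathcal K_0$ with $r=1/h$ and iterate $m$ times. Since $m\theta\ge4$, the final diameters are at most $(2h^\theta)^m/h+2h^2\le3h^2$. Therefore
$$\mathcal K_m\text{ contains a }3h^2\text{-net }\mathcal M\text{ with at most }\exp(mh^{-\alpha/6})\text{ points}.\tag{12}$$

**Step 3: the future noise.** Fix values of the fields $Z$ before $t_m$ for which $I_1,\dots,I_m$ are good. Choose a net (12) for each $x_0$. The map $\tilde N=N_{t_m,t_M}$ depends only on the later fields, which are independent of the fixed ones. Apply Lemma 2 with $\tau=H$ to every pair in every net, and use (8). We get
$$|\tilde Na-\tilde Na'|_*\le H^{\alpha/5}|a-a'|_*\qquad(a,a'\in\mathcal M)$$
for all $x_0$, except with probability at most
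$$CH^{-d/2}\exp\big(2mh^{-\alpha/6}-H^{-\alpha/3}\big)\le\exp(-H^{-\alpha/4}).$$
We show next that $J$ is good whenever these inequalities hold and all the $I_i$ are good. Fubini's theorem, applied to the event in (10), then proves (10). No measurable choice of nets is needed.

**Step 4: closing the induction.** Take $f,f'\in B_{1/H}$. Choose $a,a'\in\mathcal M$ within $3h^2$ of $f_m,f_m'$. We have
$$N_Jf=P_{t_M-t_m}N_{t_0,t_m}f+\tilde Nf_m,$$
and likewise for $f'$. By (7) and (11), the first terms differ by at most $C_0C_1m(h^\theta|f-f'|_*+h^2)$.

The points $a,a'$ lie on trajectories, so (11) gives
$$|\tilde Nf_m-\tilde Na|_*+|\tilde Nf_m'-\tilde Na'|_*\le4C_1Mh^2 .$$
By Step 3 and (11),
$$|\tilde Na-\tilde Na'|_*\le H^{\alpha/5}\big(C_1|f-f'|_*+C_1Mh^2+6h^2\big).$$
Add these bounds. Passing from $x_0$ to a point $x$ within distance $\sqrt H$ costs at most a factor $e^2$. Thus, for all $x$,
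$$|N_Jf-N_Jf'|(x)\le C_2\big(mh^\theta+H^{\alpha/5}\big)\|f-f'\|_{x,H}+C_2Mh^2,$$
where $C_2$ depends **only on $d$**. We choose $M$ so that
$$2C_2m\le M^\theta.\tag{13}$$
Then $C_2mh^\theta\le H^\theta/2$ and $C_2Mh^2\le H^2$. Also $C_2H^{\alpha/5}\le H^\theta/2$ for small $H$, because $\theta<\alpha/5$. Hence $J$ is good. ∎

## 4. Proof of Theorem A

We now drop the assumption $\sigma(0)=0$. Sections 4.1 and 4.2 use only that $\sigma$ is Lipschitz.

### 4.1 Short times

**Lemma 4.** *There are $C_3=C_3(d,\alpha)$ and $k_1$, with $C_3h_{k_1}^\theta\le1$, such that the following holds. For $k_1\le k\le\ell$, $R\ge1$ and any grid time $t_0$, the event*
$$\mathcal A_k(t_0,R)=\big\{\|N_{s,t}f\|\le C_3R(t-s)^\theta\ \text{ for all }f\in B_R\text{ and grid times }t_0\le s\le t\le t_0+h_k\big\}$$
*has probability at least $1-\varepsilon_k$.*

*Proof.* By stationarity take $t_0=0$. On $\mathbb R^{n+1}$ define
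$$\hat\sigma_R(u,z)=\big(R^{-1}[\sigma(Ru)+(z-1)\sigma(0)],\,0\big).$$
This vanishes at $0$ and is Lipschitz uniformly in $R\ge1$. Its scheme sends $(f/R,1)$ to $(\Phi^\ell_{s,t}f/R,1)$. So we may assume $\sigma(0)=0$ and $R=1$.

Work on the event of Proposition 3. Split $[s,t]$ into maximal intervals $I$ of levels $k,\dots,\ell$. There are at most $2M$ of each level, so $\sum_I3|I|^\theta\le C_3(t-s)^\theta\le1$. By (9), $\|N_Ig\|\le3|I|^\theta$ for $g\in B_2$. Since $P_t$ is a contraction, the solution stays in $B_2$ at the successive endpoints. The Duhamel formula gives the bound. ∎

### 4.2 Long times

Fix $R\ge1$ and an integer $T$. With all times on the grid, let
$$\rho(t)=\sup\{\|\Phi^\ell_{s,r}f\|:\ 0\le s\le r\le t,\ f\in B_R\}.$$
Define stopping times $\tau_0=0$ and $\tau_{i+1}=\min\{t>\tau_i:\rho(t)>2\rho(\tau_i)\}$.

On $\mathcal A_k(t,\rho(t))$ we have $\rho(t+h_k)\le2\rho(t)$. By independence of the steps and Lemma 4,
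$$\mathbb P(\tau_{i+1}-\tau_i\le h_k\mid\mathcal F_{\tau_i})\le\varepsilon_k\quad\text{on }\{\tau_i<\infty\}.$$
If $\tau_j\le T$, at least $j-T/h_k$ of the first $j$ increments are at most $h_k$. A union bound over their positions gives $\mathbb P(\tau_j\le T)\le2^j\varepsilon_k^{\,j-T/h_k}$.

Apply the last assertion of Lemma 2 to $\hat\sigma_1$. With probability tending to one as $\ell\to\infty$, every single step in $[0,T]$ satisfies $\|\Phi^\ell_If\|\le2\max(\|f\|,1)$ for all $f$. In that case $\rho(\tau_{i+1})\le4\rho(\tau_i)$ whenever $\tau_{i+1}\le T$. Hence, for $k\ge k_1$ and $j\ge0$,
$$\limsup_{\ell\to\infty}\mathbb P\big(\rho(T)>4^jR\big)\le2^j\varepsilon_k^{\,j-T/h_k}.\tag{14}$$

### 4.3 Lipschitz dependence

For $j\in\mathbb N$, let $K_\ell(j)$ be the least $K$ such that
$$\|\Phi^\ell_{s,t}f-P_{t-s}f\|\le K(t-s)^\theta,\qquad\|\Phi^\ell_{s,t}f-\Phi^\ell_{s,t}f'\|\le K\|f-f'\|\tag{15}$$
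for all $f,f'\in B_j$ and all grid times $-j\le s\le t\le j$. We claim that
$$\lim_{K\to\infty}\limsup_{\ell\to\infty}\mathbb P(K_\ell(j)>K)=0.\tag{16}$$

Fix $\epsilon>0$. By (14) and stationarity there is $R$ such that, for large $\ell$, all these trajectories stay in $B_R$ with probability at least $1-\epsilon$.

Let $\Pi_R$ truncate each coordinate to $[-R,R]$, and let $\Sigma(u,u')=\int_0^1D\sigma(u'+r(u-u'))\,dr$. On $\mathbb R^{3n}$ define
$$\tilde\sigma(u,u',w)=\big(\sigma(u),\ \sigma(u'),\ \Sigma(\Pi_Ru,\Pi_Ru')\,\Pi_2w\big).$$
This is globally Lipschitz because $D\sigma$ is locally Lipschitz, so Lemma 4 applies to it. Fix $k$ so large that $C_3Rh_k^\theta\le1$ and $2jh_k^{-1}\varepsilon_k\le\epsilon$. With probability at least $1-\epsilon$, the events $\mathcal A_k(ih_k,R)$ for $\tilde\sigma$ hold on all level-$k$ intervals in $[-j,j]$.

Work on both events. Cut $[s,t]$ at the multiples of $h_k$, into at most $2j/h_k$ pieces. Each piece contributes at most $C_3R(t-s)^\theta$ to the first quantity in (15).

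For the second quantity, let $g\ne g'$ be the two states at the start of a piece, and put $\delta=\|g-g'\|$. Run the $\tilde\sigma$-scheme from $(g,g',(g-g')/\delta)$. Throughout the piece its third component satisfies $\|w\|\le1+C_3Rh_k^\theta\le2$. No truncation is therefore active, and induction over the steps gives $w=(u-u')/\delta$. So the distance at most doubles on each piece. This proves (16).

### 4.4 Passage to the limit

Let $\mathbb D=\bigcup_kh_k\mathbb Z$. Fix $s\in\mathbb D$ and $f\in E$. The difference $v$ between the solution of (6) and the Itô solution $U$ satisfies $v=\mathcal J_s(\sigma(\bar u)-\sigma(U))$. The integrand is bounded by $L|\bar v|+L|\bar U-U|$, and the last term tends to zero uniformly in $L^{p_0}$. Apply Lemma 1 on successive intervals of a fixed small length and absorb the first term. This gives $\Phi^\ell_{s,t}f\to U_{s,t}f$ in probability in $E$, for $t\in\mathbb D$.

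Fix a countable dense set $E_0\subset E$. Pass to a subsequence along which convergence holds almost surely for all $s\le t$ in $\mathbb D$ and all $f\in E_0$.

By Fatou's lemma, the tail bound (14) holds for the supremum of $\|U_{s,t}f\|$ over $f\in E_0\cap B_R$ and $s\le t$ in $\mathbb D\cap[0,T]$. Choose $k$ with $4^{p+1}\varepsilon_k\le1$ and sum over $j$. The $p$-th moment of this supremum is then at most $C\varepsilon_k^{-T/h_k}R^p$. This proves the last assertion of Theorem A. It also gives (c) once continuity is established.

By (16) and Fatou's lemma, almost surely $\liminf_\ell K_\ell(j)<\infty$ for every $j$. Fix such an $\omega$. For each $j$, the maps $\Phi^\ell_{s,t}$ are equi-Lipschitz on $B_j$ along a further subsequence. They therefore converge on $B_j$ to the continuous extension $\Phi_{s,t}$ of $U_{s,t}|_{E_0}$. This extension satisfies (15). Taking $j$ larger than $\|f\|$ and $\|\Phi_{s,r}f\|$, the equi-Lipschitz bound also passes the flow property to the limit, for times in $\mathbb D$.

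We next extend $\Phi$ to real times. Below, $K$ is uniform over bounded sets of times and data. For $s\le s'\le t$, the flow property and (15) give
$$\|\Phi_{s,t}f-\Phi_{s',t}f\|\le K\big(\|P_{s'-s}f-f\|+(s'-s)^\theta\big).$$
Let $0<r\in\mathbb D$. If $t-s\ge r$, then $\Phi_{s,t}f$ lies within $Kr^\theta$ of the precompact set $P_rB_K$. Otherwise it lies within $Kr^\theta$ of the compact set $\{P_{r'}f:0\le r'\le r\}$. So, for fixed $f$ and bounded times, the values $\Phi_{s,t}f$ form a precompact set $\mathcal C$. Consequently
$$\|\Phi_{s,t'}f-\Phi_{s,t}f\|\le\sup_{g\in\mathcal C}\|P_{t'-t}g-g\|+K(t'-t)^\theta,$$
which tends to zero uniformly as $t'-t\downarrow0$.

Thus $\Phi$ extends continuously to all $s\le t$, keeping (15) and the flow property. The same approximation by $P_rB_K$ shows that $\Phi_{s,t}$ is compact for $s<t$. On the exceptional null set put $\Phi_{s,t}=P_{t-s}$. This proves (b) and (c). Part (a) follows from the continuity in probability of $U$.

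For (d) we use the standard perfection argument. Put $\Phi^{(r)}_{s,t}(\omega)=\Phi_{s-r,t-r}(\vartheta_r\omega)$. For each $r$, uniqueness and continuity give $\Phi^{(r)}=\Phi$ almost surely. Let $\Omega_0$ be the set of $\omega$ for which $r\mapsto\Phi^{(r)}(\omega)$ is constant Lebesgue-almost everywhere. A continuous flow is determined by countably many values, so Fubini's theorem shows that $\Omega_0$ is measurable and has full measure. It is invariant, because
$$\Phi^{(r)}_{s,t}(\vartheta_{r'}\omega)=\Phi^{(r+r')}_{s+r',t+r'}(\omega).$$
Redefine $\Phi$ as this constant value on $\Omega_0$, and as the heat flow elsewhere. The displayed identity gives (d). ∎

## 5. Proof of Theorem B(i) and Corollary C

We prove (4) for classical solutions of (3). The constant $C$ will depend only on $F$, $\kappa$ and a bound for $\|\eta\|_{(1/2)}+\sup_t\|\Theta\|_{-2\kappa}$. The local theory then gives (i).

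### 5.1 An estimate at unit scale

Regard periodic functions as functions on $\mathbb R^2$, so that constants do not depend on the period. Let $\mathscr If(t)=\int_0^tP_{t-s}f(s)\,ds$. On a time interval $[0,\tau]$ with $\tau\le1$, put
$$\|f\|_{\mathbb S}=\sup_t\|f(t)\|_\beta+\|f\|_{C^{\beta/2}_tL^\infty},\qquad |\!|\!|f|\!|\!|_\gamma=\sup_tt^{\beta/2}\|f(t)\|_\gamma .$$
Write $\operatorname{com}(f,g,h)=(f\prec g)\circ h-f(g\circ h)$. We use Bony's estimates and the following standard bounds ([GIP] and [SZZ1, Appendix]):
$$\|\operatorname{com}(f,g,h)\|_{3\beta-2}\lesssim\|f\|_\beta\|g\|_\beta\|h\|_{\beta-2},$$
$$\|\mathscr If\|_{\mathbb S}\lesssim\sup_t\|f\|_{\beta-2},\qquad\|\mathscr If\|_{\mathbb S}+|\!|\!|\mathscr If|\!|\!|_{2\beta}\lesssim|\!|\!|f|\!|\!|_{2\beta-2},$$
$$\sup_t\|\mathscr I(f\prec g)-f\prec\mathscr Ig\|_{2\beta}\lesssim\|f\|_{\mathbb S}\sup_t\|g\|_{\beta-2}.$$
Define the seminorms
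$$[f]_k=\sup_{0<|x-y|\le2^{-k}}\frac{|f(x)-f(y)|}{(2^k|x-y|)^\beta}.$$

**Lemma 5.** *There are $\delta_0,C>0$, depending only on $F$ and $\kappa$, with the following property. Let $\eta,Y$ be smooth and periodic, and suppose that for $t\in[0,1]$,*
$$\|\eta\|_{\beta-2}+\|Y\|_\beta+\|\mathscr LY-\eta\|_\infty+\max_{i,l}\|Y_i\circ\eta_l-c_{il}\|_{2\beta-2}\le\delta\le\delta_0 .$$
*If $u$ is a periodic solution of (3) with $[u_0]_0\le1$, then $\sup_{t\le1}\|u(t)-P_tu_0\|_\beta\le C\delta$.*

No bound on $\|u_0\|_\infty$ is assumed.

*Proof.* Put $v=u-P_tu_0$ and $v^\sharp=v-F_i(u)\prec Y_i$. Let $\mathcal N(\tau)=\|v\|_{\mathbb S}+|\!|\!|v^\sharp|\!|\!|_{2\beta}$, computed on $[0,\tau]$. The right side of (3) is bounded and $Y$ is smooth, so $\mathcal N$ is continuous and $\mathcal N(0+)=0$. It suffices to show that $\mathcal N\le1$ implies $\mathcal N\lesssim\delta$.

Assume $\mathcal N\le1$. Then
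$$|u(t,y)-u(s,z)|\lesssim|t-s|^{\beta/2}+|y-z|^\beta+|y-z|,$$
so $\|F(u)\|_{\mathbb S}+\|DF(u)\|_{\mathbb S}\lesssim1$.

Write $R_l=F_l(u)-DF_l(u)\prec u=\sum_jr_j$, where $r_j=\Delta_jF_l(u)-\sum_{i<j-1}\Delta_iDF_l(u)\,\Delta_ju$. The terms with $j\le0$ are bounded. For $j\ge1$, with $K_j$ the kernel of $\Delta_j$,
$$r_j(x)=\iint K_j(x-y)K_{<j-1}(x-z)\big[F_l(u(y))-F_l(u(z))-DF_l(u(z))(u(y)-u(z))\big]\,dy\,dz .$$
This is $O(2^{-2\beta j})$ and has spectrum in a ball of radius $C2^j$. Hence $\|R_l\|_{2\beta}\lesssim1$. The paraproduct $DF_l(u)\prec P_tu_0$ involves only the blocks $j\ge1$ of $u_0$, which are $O(2^{-j\beta})$. So its $C^{2\beta}$ norm is $O(t^{-\beta/2})$.

We have $\mathscr Lv=F_l(u)\prec\eta_l+\mathcal R$, where
$$\begin{aligned}\mathcal R={}&F_l(u)\succ\eta_l+\big(R_l+DF_l(u)\prec(P_tu_0+v^\sharp)\big)\circ\eta_l+\operatorname{com}\big(DF_l(u),F_i(u)\prec Y_i,\eta_l\big)\\&+DF_l(u)\operatorname{com}(F_i(u),Y_i,\eta_l)+(DF_l\,F_i)(u)\,(Y_i\circ\eta_l-c_{il}).\end{aligned}$$
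Since $3\beta>2$, the bounds above give $|\!|\!|\mathcal R|\!|\!|_{2\beta-2}\lesssim\delta$. Therefore $\|v\|_{\mathbb S}\lesssim\delta$. Finally,
$$v^\sharp=\big(\mathscr I(F_l(u)\prec\eta_l)-F_l(u)\prec\mathscr I\eta_l\big)-F_l(u)\prec\big(P_tY_l(0)+\mathscr I(\mathscr LY_l-\eta_l)\big)+\mathscr I\mathcal R .$$
Each term is $O(\delta)$ in $|\!|\!|\cdot|\!|\!|_{2\beta}$. ∎

### 5.2 Rescaling

Let $k\ge1$, $\lambda=2^{-k}$ and $\mathcal Tf(t,x)=f(s+\lambda^2t,\lambda x)$. Then $\mathcal Tu$ solves (3) with noise $\tilde\eta=\lambda^2\mathcal T\eta$ and constants $\lambda^2c$. Put $Y=(1-\Delta_{-1})\mathcal TX$.

We have $\Delta_j\mathcal T=\mathcal T\Delta_{j+k}$ for $j\ge0$, and $\Delta_{-1}\mathcal T=\mathcal T\sum_{j<k}\Delta_j$. Also $\|\Delta_jX\|_\infty\lesssim2^{-j}\sqrt{j+2}$. Hence
$$2^{-j}\|\Delta_j\tilde\eta\|_\infty+2^j\|\Delta_jY\|_\infty\lesssim\lambda\sqrt{j+k+2},\qquad\mathscr LY-\tilde\eta=-\Delta_{-1}\tilde\eta-\lambda^2Y .$$
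In $Y\circ\tilde\eta$, the terms containing $\Delta_jY$ with $j\ge1$ are exactly the terms of $\lambda^2\mathcal T(X\circ\eta)$ containing $\Delta_{j+k}X$. All remaining terms of the two sums total $O(\lambda^2k^2)$ in $L^\infty$. Moreover, $\|\lambda^2\mathcal T\Theta\|_{-2\kappa}\lesssim\lambda^{2-2\kappa}$.

So for large $k$, Lemma 5 applies with $\delta\lesssim\lambda\sqrt k$. With $h=4^{-k}$ and $\delta_k=C2^{-k}\sqrt k$, it gives
$$[u(s)]_k\le1\quad\Longrightarrow\quad u(s+r)=P_ru(s)+v_r,\quad\|v_r\|_\infty+[v_r]_k\le\delta_k\quad(0\le r\le h).\tag{17}$$

### 5.3 Iteration

The heat semigroup satisfies $[P_tf]_k\le[f]_k$ and $[P_{ih}f]_k\le Ci^{-1/2}\|f\|_\infty$. Suppose $[u(s)]_k\le\frac12$. Iterating (17) and using the discrete Duhamel formula,
$$[u(s+Jh)]_k\le\tfrac12+C\delta_k\sum_{i=0}^{J-1}(1+i)^{-1/2}\le\tfrac12+2C\delta_k\sqrt J .$$
This stays below $\frac34$, so that (17) remains applicable, for $J\le J_k=\lfloor c_0\delta_k^{-2}\rfloor$ with $c_0$ small. Call these $J_k$ steps *stage $k$*. For large $k$ the stage lasts $J_kh\ge c_1/k$, with $c_1>0$. During it $[u]_k\le1$, and $\|u\|_\infty$ increases by at most $J_k\delta_k\lesssim2^k$.

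At the end of stage $k$,
$$[u]_{k+1}\le2^{-\beta}[u]_k\le\tfrac34\,2^{-2/3}<\tfrac12,$$
so stage $k+1$ can begin. We may start at a stage $k_*\le C\log(2+\|u_0\|_\beta)$. Since $\sum1/k=\infty$, the stages cover all times, and time $t$ belongs to a stage $k\le k_*e^{t/c_1}$. In that stage $\|u(t)\|_\beta\lesssim\|u_0\|_\infty+2^k$. This proves (4). ∎

*Proof of Corollary C.* For white noise, $\Delta_j\eta_i(x)$ is Gaussian with variance $O(4^j)$. By Bernstein's inequality, its supremum is comparable to its maximum over $O(4^j)$ points. Gaussian tails and the Borel–Cantelli lemma give $\|\eta\|_{(1/2)}<\infty$ almost surely. Convolution with a probability density does not increase this norm.

The centred resonant products of the mollified noises converge in probability in $C^{-2\kappa}$. This is the second-chaos estimate of [GIP, Section 5]; for independent components the same estimate holds with no subtraction. Passing to a subsequence, white noise is almost surely an enhanced noise of order $\frac12$. Theorem B(i) applies. ∎

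## 6. Proof of Theorem B(ii)

The two components take turns. One solves the free heat equation and has a very large gradient. Its sine and cosine resonate with the noise and drive the other component to a larger amplitude.

### 6.1 The solution

We may assume $\frac12\le a\le1$. For $j\ge0$, let $n_j$ be the least power of two with $n_j\ge2(j+1)^a$. Then $n_{j+1}/n_j\in\{1,2\}$. Define
$$t_1=0,\qquad t_{j+1}-t_j=n_j^{-2},\qquad T_*=\lim_jt_j,\qquad w_j(t,x)=2^je^{-n_j^2(t-t_j)}\cos(n_jx_1).$$
Each $w_j$ solves the heat equation. Note that $T_*<\infty$ exactly when $a>\frac12$.

The heat equation on a circle is null controllable: any $L^2$ state can be driven to zero, in any positive time, by an $L^2$ forcing supported in any given nonempty open set [LR]. Use this on $\mathbb R/4\pi\mathbb Z$, in the time interval $(\frac13,\frac23)$ and the set $\{|\sin y|>\frac34\}$. Then mollify in $(s,y)$ with a kernel even in $y$, and normalise. For each $\nu\in\{\frac12,1,2\}$ we obtain a smooth function $z_\nu(s,y)$ with
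$$z_\nu=e^{-\nu^2s}\cos\nu y\ \ (s\le\tfrac14),\qquad z_\nu=0\ \ (s\ge\tfrac34),$$
$$\operatorname{supp}(\partial_s-\partial_y^2)z_\nu\subset\mathcal O:=[\tfrac14,\tfrac34]\times\{|\sin y|\ge\tfrac12\}.$$

On $[t_j,t_{j+1}]$, $j\ge1$, use the variables $s=n_j^2(t-t_j)$ and $y=n_jx_1$. Since $n_j$ is even, $4\pi$-periodic functions of $y$ are functions on $\mathbb T^2$. In these variables
$$w_j=2^je^{-s}\cos y,\qquad w_{j\pm1}=2^jA_\pm e^{-\nu_\pm^2s}\cos\nu_\pm y,$$
where $\nu_\pm=n_{j\pm1}/n_j$, $A_-=(2e)^{-1}$ and $A_+=2e^{\nu_+^2}$. Put
$$v_j=2^j\big(A_-z_{\nu_-}-A_+z_{\nu_+}\big)+w_{j+1}.$$
Then $v_j=w_{j-1}$ for $s\le\frac14$ and $v_j=w_{j+1}$ for $s\ge\frac34$. Moreover $\mathscr Lv_j=2^jn_j^2g_j(s,y)$, where $g_j$ belongs to a fixed finite set of smooth functions supported in $\mathcal O$.

On $[t_j,t_{j+1}]$ set $u=(v_j,w_j)$ for even $j$ and $u=(w_j,v_j)$ for odd $j$. The pieces agree near each junction, so $u$ is smooth on $[0,T_*)\times\mathbb T^2$. Define
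$$\xi_j=2^jn_j^2\,g_j\,e^{\mathrm iw_j},\qquad\eta_1+\mathrm i\eta_2=\sum_{j\text{ even}}\xi_j,\qquad\eta_3+\mathrm i\eta_4=\sum_{j\text{ odd}}\xi_j ,$$
with sums over $j\ge1$. Since $\cos^2+\sin^2=1$, the function $u$ solves (5) classically on $[0,T_*)$. Also $\|u(t_j)\|_\infty\ge2^j$.

For $a>\frac12$ this is blow-up in finite time. For $a=\frac12$ we have $t_j\le\log j$, so $\|u(t_j)\|_\infty\ge2^{\exp t_j}$. It remains to lift $\eta$ to an enhanced noise of order $a$ whose equation is (5).

### 6.2 Size of the noise

Let $\Lambda_j=2^jn_j$. On $\mathcal O$ we have $|\partial_yw_j|\ge2^j/(2e)$. Repeated integration by parts shows that the Fourier coefficients of $\xi_j$ in $y$, at frequencies $|\mu|\le2^j/12$, are $O(2^{-Kj})$ for every $K$. Hence, for a small $c_0>0$,
$$\|\Delta_i\xi_j\|_\infty\lesssim2^{-j}\quad(2^i\le c_0\Lambda_j),\qquad\|\Delta_i\xi_j\|_\infty\lesssim\Lambda_jn_j\quad(\text{all }i).$$
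If $2^i>c_0\Lambda_j$, then $n_j\lesssim(i+2)^a$. Therefore
$$\sup_j\|\xi_j\|_{(a)}<\infty,\qquad\sup_t\|\xi_j(t)\|_{-1-\kappa}\lesssim n_j\Lambda_j^{-\kappa}\to0.\tag{18}$$
The $\xi_j$ have disjoint supports in time.

Call $\{1,2\}$ and $\{3,4\}$ the two *groups* of indices. Define
$$\Theta_{il}=X_i\circ\eta_l\ \text{ if }i,l\text{ are in different groups},\qquad\Theta_{il}=0\ \text{ otherwise}.$$
For (5) we have $DF_l\,F_i=0$ whenever $i,l$ are in the same group. So the counterterm $(X_i\circ\eta_l-\Theta_{il})DF_l\,F_i$ vanishes. On $[0,T_*)$, the equation driven by $(\eta,\Theta)$ is the classical system (5).

For $t\ge t_{j+1}$, the contribution of $\xi_j$ to $X(t)$ has been smoothed for a time at least $n_j^{-2}/4$. Its Fourier coefficients gain a factor $e^{-\mu^2/4}$. With the low-frequency bound above, this makes its $C^2$ norm $O(2^{-j})$.

On $[t_j,t_{j+1}]$ only one group of noises is nonzero. For $i$ in the other group, summing the earlier contributions gives $\|X_i\|_2\lesssim1$. Thus
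$$\|\Theta(t)\|_\infty\lesssim\|\xi_j(t)\|_{-1-\kappa}\qquad(t_j\le t\le t_{j+1}).$$
By (18), the truncations $(\eta^J,\Theta^J)=\mathbf 1_{t\le t_J}(\eta,\Theta)$ converge to $(\eta,\Theta)$ in $L^\infty(\mathbb R;C^{-1-\kappa}\times C^{-2\kappa})$. They are smooth, and $\|\eta^J\|_{(a)}$ is bounded.

### 6.3 Approximation by smooth pairs

Fix $J$, and let $X^J$ be associated with $\eta^J$. The real matrix $S_{il}=X^J_i\circ\eta^J_l-\Theta^J_{il}$ is smooth, has compact support in time, and depends only on $(t,x_1)$. For a large constant $c$, the Hermitian matrix
$$H=4c\,\mathrm{Id}-2(S+S^{\mathsf T})-2\mathrm i(S-S^{\mathsf T})$$
is uniformly positive definite. Let $z^1,\dots,z^4$ be the columns of $H^{1/2}$. For a large integer $K$ put
$$\phi_r=rKx_2+r^2K^2t,\qquad\chi=\sum_{r=1}^4rK\operatorname{Re}\big(z^re^{\mathrm i\phi_r}\big).$$
The operator $(\mathscr L+1)^{-1}$ has $L^\infty$ norm at most $K^{-2}$ on functions of the form $e^{\mathrm irKx_2}f(t,x_1)$. A direct computation therefore gives
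$$Y:=(\mathscr L+1)^{-1}\chi=\sum_r\frac1{rK}\operatorname{Re}\frac{z^re^{\mathrm i\phi_r}}{1+\mathrm i}+O(K^{-3})\quad\text{in }L^\infty .$$
Both $\chi$ and $Y$ have spatial frequencies at least $K$, and their sizes are $O(K)$ and $O(K^{-1})$. So, as $K\to\infty$ and uniformly in time, $\chi\to0$ in $C^{-1-\kappa}$ and in $\|\cdot\|_{(a)}$. By Bony's estimates, the terms $Y\prec\chi$, $Y\succ\chi$, $X^J\circ\chi$ and $Y\circ\eta^J$ all tend to zero in $C^{-2\kappa}$.

In the product $Y_i\chi_l$, the terms with nonzero $x_2$-frequency are bounded and have frequency at least $K$. They also vanish in $C^{-2\kappa}$. The remaining terms converge uniformly to
$$\frac12\sum_r\operatorname{Re}\frac{z_i^r\overline{z_l^r}}{1+\mathrm i}=\frac14\big(\operatorname{Re}H_{il}+\operatorname{Im}H_{il}\big)=c\,\delta_{il}-S_{il}.$$
Hence $(X^J+Y)_i\circ(\eta^J+\chi)_l-c\,\delta_{il}\to\Theta^J_{il}$. A diagonal choice of $K$ shows that $(\eta,\Theta)$ is an enhanced noise of order $a$. ∎

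## References

[BC] B. Bringmann, S. Cao, *Global well-posedness of the dynamical sine-Gordon model up to $6\pi$*, arXiv preprint (2024).

[BCCH] Y. Bruned, A. Chandra, I. Chevyrev, M. Hairer, *Renormalising SPDEs in regularity structures*, J. Eur. Math. Soc. 23 (2021).

[CF] K. Chouk, P. Friz, *Support theorem for a singular SPDE: the case of gPAM*, Ann. Inst. H. Poincaré Probab. Statist. 54 (2018).

[CFW] A. Chandra, G. L. Feltes, H. Weber, *A priori bounds for 2-d generalised parabolic Anderson model*, arXiv preprint (2024).

[CK] E. Carlen, P. Krée, *$L^p$ estimates on iterated stochastic integrals*, Ann. Probab. 19 (1991).

[D] A. M. Davie, *Uniqueness of solutions of stochastic differential equations*, Int. Math. Res. Not. (2007).

[EFNT] A. Eden, C. Foias, B. Nicolaenko, R. Temam, *Exponential Attractors for Dissipative Evolution Equations*, Masson/Wiley, 1994.

[ES] S. Esquivel, F. Schwarzfischer, *A priori bounds for the generalized parabolic Anderson model in the full subcritical regime*, arXiv:2608.22911.

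[EW] S. Esquivel, H. Weber, *A stochastic flow for the stochastic Allen–Cahn equation with multiplicative noise*, arXiv:2608.23540.

[Fl] F. Flandoli, *Regularity Theory and Stochastic Flows for Parabolic SPDEs*, Gordon and Breach, 1995.

[GIP] M. Gubinelli, P. Imkeller, N. Perkowski, *Paracontrolled distributions and singular PDEs*, Forum Math. Pi 3 (2015).

[H] M. Hairer, *A theory of regularity structures*, Invent. Math. 198 (2014).

[HN] R. Hesse, A. Neamţu, *Global solutions and random dynamical systems for rough evolution equations*, arXiv:1811.09517.

[HP] M. Hairer, É. Pardoux, *A Wong–Zakai theorem for stochastic PDEs*, J. Math. Soc. Japan 67 (2015).

[HR] M. Hairer, T. Rosati, *Global existence for perturbations of the 2D stochastic Navier–Stokes equations with space-time white noise*, Ann. PDE 10 (2024).

[LR] G. Lebeau, L. Robbiano, *Contrôle exact de l'équation de la chaleur*, Comm. Partial Differential Equations 20 (1995).

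[M] V. Z. Meshkov, *On the possible rate of decay at infinity of solutions of second order partial differential equations*, Math. USSR-Sb. 72 (1992).

[SS] J. Sauer, R. Steele, *Pathwise global-in-time existence for the generalised KPZ equation in the full subcritical regime*, arXiv:2609.09096.

[SZZ1] H. Shen, R. Zhu, X. Zhu, *Global well-posedness for 2D generalized parabolic Anderson model via paracontrolled calculus*, arXiv preprint (2024).

[SZZ2] H. Shen, R. Zhu, X. Zhu, *Global well-posedness for generalized parabolic Anderson model on the whole plane*, arXiv:2606.26681.

[W] J. B. Walsh, *An introduction to stochastic partial differential equations*, Lecture Notes in Math. 1180, Springer, 1986.
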